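# Beating Bourgain's Bound in Uniformly Convex Spaces via Random Submatrices

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how far an $n$-point subset of a uniformly convex Banach space can be from Euclidean. Bourgain's theorem gives distortion $O(\log n)$ for every $n$-point metric. For subsets of $L_r$ with $r>2$ this was improved only recently, and to our knowledge no improvement was known for a general uniformly convex space. We show that a polynomial improvement always holds. Every such space can be renormed to be $p$-uniformly smooth for some $1<p<2$, and we prove that its $n$-point subsets then embed into Hilbert space with distortion $O((\log n)^{1/p})$.

We also prove that Lipschitz maps from these subsets into Hilbert space extend to the whole space with loss $O((\log n)^{1/p-1/2})$. This carries the Marcus–Pisier theorem from $L_p$ to all $p$-uniformly smooth spaces. Finally, we construct random partitions with separation modulus $O((\log n)^{1/p})$, which is optimal.

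All of these results follow from one martingale inequality. We prove it by a method resembling the multi-rate submatrix sampling that Bakshi, Chepurko and Jayaram used to test positive semi-definiteness.

## 1 Introduction

Embeddings into Hilbert space are a basic tool in geometry and in the design of algorithms. The *Euclidean distortion* $c_2(X)$ of a finite metric space is the least $D$ for which some $F:X\to\ell_2$ satisfies $d(x,y)\le\|F(x)-F(y)\|_2\le D\,d(x,y)$ for all $x,y$. Responding to a question of Johnson and Lindenstrauss [JL84], Bourgain [Bou85] proved that $c_2(X)=O(\log n)$ when $|X|=n$. Expanders show that this is tight [LLR95].

One expects to do better when the points lie in a normed space with a round unit ball, but this has been hard to prove. Even for the classical spaces $L_r$, an $o(\log n)$ bound for all $r>2$ was first obtained in 2025, by Naor and Ren [NR25]. Their argument uses the structure of $L_r$. This leaves the following question.

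> *Is uniform convexity of the ambient norm, by itself, enough to beat Bourgain's bound?*

Our approach has a parallel in property testing. Bakshi, Chepurko and Jayaram [BCJ20] showed that a large negative eigenvalue of a matrix with bounded entries is visible in random submatrices whose size does not depend on the dimension. To get a tight bound, they sample at a geometric sequence of rates and replace the true witness by a vector suited to the sample. The obstacle in our problem is also a bounded matrix, with one column for each step of an arbitrarily long random walk. A similar strategy removes the dependence on the length of the walk.

**The setting.** Let $1<p<2$ and $S\ge1$. A real normed space $Z$ is *$(p,S)$-smooth* if
$$\|x+y\|^p+\|x-y\|^p\le 2\|x\|^p+2S^p\|y\|^p\qquad\text{for all }x,y\in Z.\tag{1}$$
A Banach space is *superreflexive* if it has an equivalent uniformly convex norm. By Pisier's renorming theorem [Pis75], every superreflexive space has an equivalent $(p,S)$-smooth norm for some such $p$ and $S$. See [BCL94] for the form (1). We consider two problems.

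**Problem 1.1 (Embedding).** Let $Z$ be superreflexive. Is $c_2(X)=o(\log n)$ for all $n$-point sets $X\subseteq Z$?

**Problem 1.2 (Extension).** Let $Z$ be $(p,S)$-smooth and let $X\subseteq Z$ have $n$ points. Does every $1$-Lipschitz map $X\to\ell_2$ extend to $Z$ with Lipschitz constant $O((\log n)^{1/p-1/2})$?

Marcus and Pisier [MP84] proved the bound in Problem 1.2 for $Z=L_p$. The bound for general spaces is $O(\sqrt{\log n})$ [JL84].

### 1.1 Our Contributions

We answer both problems affirmatively. In the statements below, $Z$ is $(p,S)$-smooth and $X\subseteq Z$ has $n\ge2$ points. The notation $O_p$ hides factors depending only on $p$.

**Theorem 5.4 (Embedding).** *We have $c_2(X)=O_p\big(S(\log n)^{1/p}\big)$.*

Renorming changes distortion by a constant factor, so this settles Problem 1.1 with a polynomial saving.

**Corollary 1.3.** *For every superreflexive space there are $C,\eta>0$ such that each of its $n$-point subsets has Euclidean distortion at most $C(\log n)^{1-\eta}$.*

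**Theorem 4.2 (Extension into Hilbert space).** *Every $1$-Lipschitz map from $X$ to a Hilbert space extends to $Z$ with Lipschitz constant $O_p\big(S(\log n)^{1/p-1/2}\big)$.*

For an arbitrary target, the general bound is $O(\log n/\log\log n)$ [LN05]. We improve this polynomially as well.

**Theorem 5.6 (Extension into any normed space).** *Every $1$-Lipschitz map from $X$ to a normed space extends to $Z$ with Lipschitz constant $O_p\big(S(\log n)^{1/p}\big)$.*

**A remark on tightness.** Our martingale inequality and the clustering bound below are optimal (Section 6). We do not know whether the exponents in the three theorems above are optimal.

### 1.2 Connections to Clustering and Laplacians

The *separation modulus* $\mathrm{SEP}(X)$ is the least $\sigma$ with the following property. For every $\Delta>0$ there is a random partition of $X$ into sets of diameter at most $\Delta$ that separates each pair $x,y$ with probability at most $\sigma\,d(x,y)/\Delta$. Over all $n$-point metrics the worst case is $\Theta(\log n)$ [Bar96].

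**Theorem 5.5 (Clustering).** *We have $\mathrm{SEP}(X)=O_p\big(S(\log n)^{1/p}\big)$.*

Theorem 5.4 also transfers positive semi-definite inequalities to vector-valued functions. Let $g,h$ be nonnegative edge weights on $n$ vertices whose Laplacians satisfy $\mathbf L_h\preceq\mathbf L_g$. Applying this inequality to each coordinate of the embedding gives, for all $x_1,\dots,x_n\in Z$,
$$\sum_{i,j}h_{ij}\|x_i-x_j\|^2\le O_p\big(S^2(\log n)^{2/p}\big)\sum_{i,j}g_{ij}\|x_i-x_j\|^2 .$$

### 1.3 Related Work

Improving on [ALN08], Chang, Naor and Ren [CNR24] proved $c_2(X)=O(\sqrt{\log n})$ for subsets of any space that embeds quasisymmetrically into Hilbert space. This includes $L_r$ for $1\le r\le2$. For $r>2$, Naor and Ren [NR25] obtained distortion $r^3(\log n)^{1/2+o(1)}$ and separation modulus $O(r^2\sqrt{\log n})$; see also [KPS25]. Theorem 5.5 was known for $L_p$ [LN03]. These arguments start from a given map into Hilbert space, or from stable random variables. Neither is available for a general norm satisfying (1).

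Ball [Bal92] reduced Lipschitz extension to inequalities for reversible Markov chains. Naor, Peres, Schramm and Sheffield [NPSS06] proved such inequalities by splitting a chain into a forward and a backward martingale. For $2$-uniformly smooth spaces this gives extension with constant loss. We use both ideas in Section 4. For $p<2$, the resulting quadratic estimate deteriorates with the length of the walk, which is not bounded in terms of $n$.

Section 3 resembles [BCJ20] in strategy, although it uses none of the lemmas there. It also has close relatives in probability and learning theory. For independent increments, estimates like Proposition 3.3 follow from Maurey's empirical method [Car85] and Dudley's chaining. For martingales, the sequential covers of [RST15] lose logarithms of the time horizon. The fractional covers of [ABD+21] and Block, Dagan and Rakhlin [BDR21] remove this loss. Proposition 3.3 is a bound of that kind, and our sampled submatrices form an explicit fractional cover. We give a direct proof, and our main contribution is its use in metric geometry.

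Section 5 borrows two further ideas. Bounding Hellinger energy by entropy appears in [EK10, BDKY15]. Charging each scale to the growth of balls comes from [FRT04, KLMN05].

### 1.4 Technical Overview

**From geometry to a bounded matrix.** By duality, our problems reduce to showing that reversible walks in $Z$ are nearly diffusive. Condition (1) allows a martingale with $T$ unit steps to travel distance $T^{1/p}$, far more than $\sqrt T$. However, we only need to measure distances between $n$ points, and a set $W$ of at most $n^2$ linear functionals suffices for that.

Write the steps as $\varepsilon_tz_t$ with random signs $\varepsilon_t$, normalized so that $\sum_t\|z_t\|^2\le1$. The relevant data form the matrix
$$\mathbf G_{w,t}=\langle w,z_t\rangle/\|z_t\|\in[-1,1].$$
We must bound the largest signed, weighted row sum of $\mathbf G$. A union bound over the rows gives $\sqrt{\log n}$, which would only recover Bourgain's theorem.

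**Warm-up: one random submatrix.** Sample about $k$ columns. From $O(k)$ bits about its sampled entries, we reconstruct any row up to root mean square error $k^{-1/q}$, where $1/p+1/q=1$. A union bound over the reconstructions costs $\sqrt k$, and one over the residuals costs $k^{-1/q}\sqrt{\log n}$. Balancing the two already beats $\sqrt{\log n}$ polynomially.

**Switching the witness.** Each column depends on the earlier signs, so the reconstruction must not look ahead. We therefore replace the maximizing functional $w$ by a sequence of functionals, each fitted only to the columns sampled so far. Smoothness limits how much this sequence can err.

**Varying the rate.** To get the optimal exponent, we sample at every rate $k=1,2,4,\dots$ up to about $\log n$ and compare consecutive reconstructions. Rate $k$ costs $\sqrt k\cdot k^{-1/q}$, so the total is $O_p((\log n)^{1/p-1/2})$.

**Building the embedding.** We map a point to the square root of the exit distribution of a walk started there. The martingale inequality keeps this distribution near the point, and an entropy bound makes it vary slowly. The entropy bound costs a further factor $\sqrt{\log n}$. Nesting these maps across scales costs only a constant.

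## 2 Preliminaries

Throughout, $Z$ is $(p,S)$-smooth, $q=p/(p-1)>2$, and $\gamma=1/p-1/2=1/2-1/q$. Logarithms are natural. For a finite symmetric subset $W$ of the unit ball of $Z^*$, define the seminorm
$$|x|_W=\max_{w\in W}\langle w,x\rangle\le\|x\|.$$
We say $W$ *norms* a finite set $A$ if $|a-b|_W=\|a-b\|$ for all $a,b\in A$. For $|A|\ge2$, Hahn–Banach gives such a $W$ with $|W|\le|A|^2$.

Let $\varepsilon_1,\dots,\varepsilon_T$ be independent uniform signs. A sequence is *predictable* if its $t$-th term depends only on $\varepsilon_1,\dots,\varepsilon_{t-1}$.

**Fact 2.1.** *Fix a subgradient $J(x)\in Z^*$ of $\frac1p\|\cdot\|^p$ at each $x$. Then*
$$\tfrac1p\|x+y\|^p\le\tfrac1p\|x\|^p+\langle J(x),y\rangle+2S^p\|y\|^p .$$
*Moreover, every predictable sequence in $Z$ satisfies $\mathbb E\|\sum_t\varepsilon_tz_t\|^p\le S^p\,\mathbb E\sum_t\|z_t\|^p$.*

*Proof.* For the first claim, combine (1) with $\frac1p\|x-y\|^p\ge\frac1p\|x\|^p-\langle J(x),y\rangle$. For the second, apply (1) to one sign at a time. ∎

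**Fact 2.2.** *Let $\mathcal A$ be a finite family of predictable real sequences, and let $a\in\mathcal A$ be chosen as any function of the signs. For every $\lambda>0$,*
$$\mathbb E\sum_t\varepsilon_ta_t\le\frac{\log|\mathcal A|}{\lambda}+\frac\lambda2\,\mathbb E\sum_ta_t^2 .$$

*Proof.* Each fixed member of $\mathcal A$ satisfies $\mathbb E\exp\big(\lambda\sum\varepsilon_ta_t-\frac{\lambda^2}2\sum a_t^2\big)\le1$, since $\cosh x\le e^{x^2/2}$. For the chosen member this expectation is therefore at most $|\mathcal A|$. Apply Jensen's inequality. ∎

We use the minimax theorem in the following form.

**Fact 2.3.** *Let $g_1,\dots,g_r$ be continuous convex functions on a compact convex set. Suppose that for all positive weights $\lambda_i$, some point satisfies $\sum\lambda_ig_i\le0$. Then some point satisfies $g_i\le0$ for all $i$.*

**Networks.** A *network* is a finite connected graph on a set $V$ with conductances $c_{xy}=c_{yx}\ge0$. Its random walk moves from $x$ to $y$ with probability $c_{xy}/\deg(x)$, where $\deg(x)=\sum_yc_{xy}$. The *energy* of a map $u$ from $V$ to a normed space is $\mathcal E(u)=\sum_{\{x,y\}}c_{xy}\|u(x)-u(y)\|^2$.

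Fix a nonempty boundary $B\subseteq V$. Let $h_b(x)$ be the probability that the walk from $x$ first meets $B$ at $b$, counting time $0$. The *effective conductance* between distinct $a,b\in B$ is $c^B_{ab}=\sum_xc_{ax}h_b(x)$. These are the symmetric weights of the Schur complement of the Laplacian onto $B$. If $f$ maps $B$ to a Hilbert space, its harmonic extension $F=\sum_bh_bf(b)$ satisfies the standard identity
$$\mathcal E(F)=\sum_{\{a,b\}\subseteq B}c^B_{ab}\|f(a)-f(b)\|^2.\tag{2}$$

## 3 A Martingale Inequality from Random Submatrices

Fix $W$ with $|W|\le N$, where $N\ge2$. The goal of this section is to show that martingales in $Z$, measured in $|\cdot|_W$, are diffusive up to a factor $(\log N)^\gamma$.

Let $m\ge1$ be a power of two with $\log N\le m\le2\log N$. Until Section 3.3, $(z_t)$ is a predictable sequence in $Z$ with $\sum_t\|z_t\|^2\le1$ for every outcome of the signs. Write $v_t=\sum_{s\le t}\|z_s\|^2$.

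### 3.1 Warm-up: Sampling at One Rate

Assume in this subsection that all columns are *light*, meaning $\|z_t\|^2\le1/m$. Fix a rate $1\le k\le m$ and put $\alpha_k=4Sk^{-1/q}$.

**The sample.** Let $\Pi_k$ be a Poisson process of intensity $k$ on $[0,1]$, independent of the signs, and let $n_k$ be its number of points. Column $t$ is *sampled* if $(v_{t-1},v_t]$ contains a point of $\Pi_k$. At most $n_k$ columns are sampled, and zero columns never are.

**The decoder.** Given a string $b\in\mathbb Z^{n_k}$, start with $\theta=0\in Z$. At time $t$, output the functional $y_t=J(\theta)$. Then, if $t$ is the $i$-th sampled column, update
$$\theta\leftarrow\theta+s_i\frac{z_t}{\|z_t\|},\qquad s_i=\operatorname{sgn}(b_i)\Big(\frac{\alpha_k|b_i|}{4S^p}\Big)^{q-1}.$$
For fixed $\Pi_k$ and $b$, the sequence $\langle y_t,z_t\rangle$ is predictable. Let $\mathcal A_k$ be the family of these sequences over all $b$ with $\|b\|_1\le k$. Since $\sum_{j\in\mathbb Z}e^{-|j|}\le e$,
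$$|\mathcal A_k|\le e^k\sum_{b\in\mathbb Z^{n_k}}e^{-\|b\|_1}\le e^{k+n_k},\qquad\text{so}\qquad\mathbb E\log|\mathcal A_k|\le2k.\tag{3}$$

**The encoder.** Given $w\in W$, we choose $b$ while running the decoder. Let $r_t=\langle w-y_t,z_t\rangle/\|z_t\|$ be the error in predicting $\mathbf G_{w,t}$, with $r_t=0$ if $z_t=0$. If $t$ is the $i$-th sampled column, let $b_i$ be $r_t/\alpha_k$ rounded toward zero. Unused coordinates of $b$ are zero.

We first check that the resulting sequence belongs to $\mathcal A_k$.

**Lemma 3.1 (Short encoding).** *The encoder always produces $\sum_i|b_i|^q\le k$. As $b$ is integral, also $\|b\|_1\le k$ and $\|b\|_2^2\le k$.*

*Proof.* Let $\Psi(\theta)=\frac1p\|\theta\|^p-\langle w,\theta\rangle$. Then $\Psi(0)=0$, and $\Psi\ge-1/q$ by Young's inequality. By Fact 2.1, the $i$-th update changes $\Psi$ by at most $-s_ir_t+2S^p|s_i|^p$.

The rounding gives $s_ir_t\ge|s_i|\alpha_k|b_i|$. Since $(p-1)(q-1)=1$, we also have $2S^p|s_i|^{p-1}=\alpha_k|b_i|/2$. Hence $\Psi$ decreases by at least
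$$\frac{|s_i|\,\alpha_k|b_i|}2=\frac{(\alpha_k|b_i|)^q}{2\cdot4^{q-1}S^q}.$$
The total decrease is at most $1/q$. Thus $\alpha_k^q\sum_i|b_i|^q\le(4S)^q=k\alpha_k^q$. ∎

Next we show that accuracy on the sampled submatrix implies accuracy on the whole row.

**Lemma 3.2 (Reconstruction).** *For every outcome of the signs and every $w\in W$,*
$$\mathbb E_{\Pi_k}\sum_t\langle w-y_t,z_t\rangle^2\le8\alpha_k^2 .$$

*Proof.* Once the signs are fixed, the intervals $(v_{t-1},v_t]$ are fixed and disjoint. The indicators $\delta_t$ of being sampled are therefore independent. Since $k\|z_t\|^2\le1$,
$$\mathbb E\delta_t=1-e^{-k\|z_t\|^2}\ge k\|z_t\|^2/2 .$$
The error $r_t$ depends only on $\delta_1,\dots,\delta_{t-1}$, and at the $i$-th sampled column $|r_t|\le\alpha_k(|b_i|+1)$. Lemma 3.1 now gives
$$\frac k2\,\mathbb E\sum_t\|z_t\|^2r_t^2\le\mathbb E\sum_t\delta_tr_t^2\le2\alpha_k^2\,\mathbb E\big(\|b\|_2^2+n_k\big)\le4k\alpha_k^2 .\qquad∎$$

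### 3.2 Combining the Rates

**Proposition 3.3.** *If $(z_t)$ is predictable and $\sum_t\|z_t\|^2\le1$ always, then $\mathbb E|\sum_t\varepsilon_tz_t|_W\le K_0$, where $1\le K_0=O_p(S(\log N)^\gamma)$.*

*Proof.* Split $(z_t)$ into two predictable sequences according to whether $\|z_t\|^2>1/m$. There are at most $m$ heavy columns, so they satisfy $\sum\|z_t\|^p\le m^{1-p/2}$ by Hölder's inequality. By Fact 2.1 they contribute at most $Sm^\gamma$. We may thus assume that all columns are light.

Let $w\in W$ maximize $\sum_t\varepsilon_t\langle w,z_t\rangle$, and put $a_t=\langle w,z_t\rangle$. The choice of $w$ depends only on the signs. For $k=1,2,4,\dots,m$, let $a^{(k)}\in\mathcal A_k$ be the sequence obtained by encoding $w$ at rate $k$. Decompose
$$a=a^{(1)}+\sum_{k=2,4,\dots,m}\big(a^{(k)}-a^{(k/2)}\big)+\big(a-a^{(m)}\big),$$
and assign these terms the rates $1$, $k$ and $m$ respectively. A term $e$ of rate $k$ has two properties.

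1. Given the Poisson processes, $e$ lies in a fixed family $\mathcal A$ of predictable sequences, with $\mathbb E\log|\mathcal A|\le3k$. This follows from (3) and, for the last term, from $\log|W|\le m$.
2. We have $(\mathbb E\sum_te_t^2)^{1/2}\le7\alpha_k$. This follows from Lemma 3.2 and the triangle inequality, using $\alpha_{k/2}\le\sqrt2\,\alpha_k$ and, for the first term, $\sum_t a_t^2\le1$.

Apply Fact 2.2 conditionally on the Poisson processes, with $\lambda=\sqrt{6k}/(7\alpha_k)$, and average over them. This gives
$$\mathbb E\sum_t\varepsilon_te_t\le7\alpha_k\sqrt{6k}\le70\,Sk^\gamma .$$
Since $\gamma>0$, the sum over all terms is $O_p(Sm^\gamma)$. ∎

### 3.3 General Martingales

Two standard arguments remove the restrictions on the increments: Burkholder's good-$\lambda$ method [Bur73] and a convexity argument of Pisier [Pis75].

**Theorem 3.4.** *There is $K=K(N)$ with $1\le K=O_p(S(\log N)^\gamma)$ such that every finitely valued martingale difference sequence $D_1,\dots,D_T$ in $Z$ satisfies*
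$$\mathbb E\Big|\sum_tD_t\Big|_W^2\le K^2\sum_t\mathbb E\|D_t\|^2 .$$

*Proof.* First let $D_t=\varepsilon_tz_t$ for an arbitrary predictable $(z_t)$. Let $M_t$ be the partial sums, $M^*=\max_t|M_t|_W$, and $\delta=1/(18K_0)$. Fix $\lambda>0$, and let $\sigma$ and $\tau$ be the first times that $|M_t|_W$ exceeds $\lambda$ and $3\lambda$. The sequence
$$z'_t=z_t\,\mathbf 1[\sigma<t\le\tau,\ v_t\le\delta^2\lambda^2]$$
is predictable, and $\sum_t\|z'_t\|^2\le\delta^2\lambda^2$.

Suppose $M^*>3\lambda$ and $v_T\le\delta^2\lambda^2$. Then $|M_\sigma|_W\le2\lambda$, so $|\sum_t\varepsilon_tz_t'|_W=|M_\tau-M_\sigma|_W>\lambda$. Given that $\sigma$ is finite and given the signs up to $\sigma$, this has probability at most $K_0\delta=1/18$, by Proposition 3.3 and Markov's inequality. Therefore
$$\Pr[M^*>3\lambda]\le\tfrac1{18}\Pr[M^*>\lambda]+\Pr[v_T>\delta^2\lambda^2].$$
Integrating against $2\lambda\,d\lambda$ yields $\mathbb E(M^*)^2\le K_1^2\,\mathbb Ev_T$, where $K_1^2=18^3K_0^2$.

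For the general case, define
$$U(x)=\sup\ \mathbb E\Big[\big|x+\textstyle\sum_t\varepsilon_tz_t\big|_W^2-2K_1^2\sum_t\|z_t\|^2\Big],$$
with the supremum over all finite predictable sequences. The function $U$ is convex, and the first part gives $|x|_W^2\le U(x)\le2|x|_W^2$. Taking $z$ as the first step shows that
$$U(x+z)+U(x-z)\le2U(x)+4K_1^2\|z\|^2 .$$
If $D$ has mean zero, then $\mathbb EU(x-D)\ge U(x)$ by convexity. Hence $\mathbb EU(x+D)\le U(x)+4K_1^2\,\mathbb E\|D\|^2$. Applying this conditionally at each step, starting from $U(0)=0$, proves the theorem with $K=2K_1$. ∎

## 4 Lipschitz Extension into Hilbert Space

For Hilbert-valued maps, passing to a Schur complement cannot increase energy. We show that for $Z$-valued maps the increase is small when the boundary energy is measured in $|\cdot|_W$.

**Lemma 4.1.** *For every network with boundary $B$, every $u:V\to Z$, and every $W$ with $|W|\le N$,*
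$$\sum_{\{a,b\}\subseteq B}c^B_{ab}\,|u(a)-u(b)|_W^2\le9K(N)^2\,\mathcal E(u).$$

*Proof.* Let $R=\sum_{a\in B}\deg(a)$. Start the walk $(\xi_t)$ at $a\in B$ with probability $\deg(a)/R$, and stop it at its first return $\tau\ge1$ to $B$. We use three properties of this excursion.

- For $a\ne b$, we have $\Pr[\xi_0=a,\ \xi_\tau=b]=c^B_{ab}/R$.
- Its law is invariant under reversal. Indeed, the probability of a path is the product of its conductances, divided by $R$ and by the degrees of its interior vertices.
- By the cycle formula for stationary measures, the expected number of times $t<\tau$ with $\xi_t=x$ is $\deg(x)/R$.

Write $u_t=u(\xi_t)$. The third property gives
$$Q:=\mathbb E\sum_{t<\tau}\|u_{t+1}-u_t\|^2=2\mathcal E(u)/R .$$
Let $\beta(x)$ be the expected increment of $u$ in one step from $x$, and set
$$M=\sum_{t=1}^{\tau-1}\big(u_{t+1}-u_t-\beta(\xi_t)\big),\qquad M'=\sum_{t=1}^{\tau-1}\big(u_{t-1}-u_t-\beta(\xi_t)\big).$$
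Then
$$2(u_\tau-u_0)=(u_1-u_0)+(u_\tau-u_{\tau-1})+M-M' .$$

The terms of $M$ are martingale differences, and their expected squared norms sum to at most $4Q$. Theorem 3.4 and Fatou's lemma give $\mathbb E|M|_W^2\le4K^2Q$. By reversal, $M'$ has the same law as $M$. The triangle inequality now gives
$$\big(\mathbb E|u_\tau-u_0|_W^2\big)^{1/2}\le(1+2K)\sqrt Q\le3K\sqrt Q .$$
Square this and multiply by $R/2$. ∎

**Theorem 4.2.** *If $X\subseteq Z$ has $n\ge2$ points, every $1$-Lipschitz map $f$ from $X$ to a Hilbert space extends to $Z$ with Lipschitz constant $O_p(S(\log n)^{1/p-1/2})$.*

*Proof.* Let $W$ norm $X$, with $|W|\le n^2$, and put $K=K(n^2)$. We seek an extension with values in the compact set $\operatorname{conv}f(X)$. By Tychonoff's theorem, it suffices to extend to each finite set $V$ with $X\subseteq V\subseteq Z$.

Take any positive weights $c_{xy}$ on the pairs of $V$, and let $F$ be the harmonic extension of $f$ from the boundary $X$. Apply (2), and then Lemma 4.1 with $u$ the inclusion map:
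$$\sum_{\{x,y\}}c_{xy}\|F(x)-F(y)\|^2\le\sum_{\{a,b\}\subseteq X}c^X_{ab}|a-b|_W^2\le9K^2\sum_{\{x,y\}}c_{xy}\|x-y\|^2 .$$
By Fact 2.3, some extension is $3K$-Lipschitz on all of $V$. ∎

## 5 Euclidean Embeddings

**Definition 5.1.** A *soft partition* of a finite set $C\subseteq Z$ at scale $\Delta$ is a finite family of functions $\varphi_b:C\to[0,1]$ with $\sum_b\varphi_b^2=1$, each supported on a set of diameter at most $\Delta$. We view $\varphi=(\varphi_b)_b$ as a map into the Euclidean unit sphere.

Points at distance greater than $\Delta$ receive orthogonal vectors. Our task is to make $\varphi$ Lipschitz.

### 5.1 A Single Scale

**Lemma 5.2.** *Let $C,A\subseteq Z$ be finite, with $|A|\le s$ and $s\ge2$. Suppose every point of $C$ is within distance $\rho$ of $A$. Then $C$ has a soft partition $(\varphi_b)_{b\in A}$ with Lipschitz constant $O_p(S(\log s)^{1/p}/\rho)$, such that $\varphi_b(x)=0$ whenever $\|x-b\|\ge6\rho$. In particular, it is a soft partition at scale $12\rho$.*

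*Proof.* Rescale so that $\rho=1$, and choose $\pi:C\to A$ with $\|x-\pi(x)\|\le1$. We may assume that $\pi$ is onto and that $|A|\ge2$. Let $W$ norm $A$, with $|W|\le s^2$. Put $K=K(s^2)$ and $L^2=5K^2\log s$. For $x,y\in C$,
$$\|x-\pi(y)\|\le1+|\pi(x)-\pi(y)|_W\le3+|x-y|_W.\tag{4}$$

We claim that there are probability vectors $\mu_x$ on $A$ such that, for all $x,y\in C$,
$$\|\sqrt{\mu_x}-\sqrt{\mu_y}\|_2^2\le L^2\|x-y\|^2,\qquad\sum_b\mu_x(b)\,(\|x-b\|-3)_+^2\le1.\tag{5}$$
These constraints are convex in $(\mu_x)_x$. By Fact 2.3, it suffices to satisfy their weighted sum. Fix positive weights $c_{xy}$ for the first family and $\nu_x$ for the second.

Form a network on $C$ with conductances $c_{xy}$. Attach to each $x$ a new vertex $x'$ by an edge of conductance $\kappa_x=4\nu_x/\log s$, and let the new vertices form the boundary $B$. Set $u(x)=u(x')=x$, so that $\mathcal E(u)=\sum_{\{x,y\}} c_{xy}\|x-y\|^2$. Define
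$$\mu_x(b)=\sum_{y:\,\pi(y)=b}h_{y'}(x)>0 .$$

*The first family.* Harmonicity at $x$ says that
$$\sum_{y\in C}c_{xy}\big(\mu_x(b)-\mu_y(b)\big)=\kappa_x\big(\mathbf 1[\pi(x)=b]-\mu_x(b)\big).$$
Multiply by $\log\mu_x(b)$ and sum over $x$ and $b$. Using $4(\sqrt r-\sqrt{r'})^2\le(r-r')(\log r-\log r')$, we get
$$4\sum_{\{x,y\}}c_{xy}\|\sqrt{\mu_x}-\sqrt{\mu_y}\|_2^2\le\sum_x\kappa_x\Big(\log\mu_x(\pi(x))+\sum_b\mu_x(b)\log\frac1{\mu_x(b)}\Big)\le4\sum_x\nu_x .$$
The last step holds because the entropy of $\mu_x$ is at most $\log s$.

*The second family.* The effective conductances are $c^B_{x'y'}=\kappa_xh_{y'}(x)$. By (4) and Lemma 4.1,
$$\sum_x\nu_x\sum_b\mu_x(b)(\|x-b\|-3)_+^2\le\frac{\log s}4\sum_{x\ne y}c^B_{x'y'}|x-y|_W^2\le\frac{\log s}4\cdot18K^2\mathcal E(u)\le L^2\mathcal E(u).$$
The two estimates together give the weighted sum of (5), which proves the claim.

It remains to truncate. By (5), $\mu_x$ has mass at least $3/4$ within distance $5$ of $x$. Put $\psi_b(x)=\sqrt{\mu_x(b)}\,\min\{1,(6-\|x-b\|)_+\}$. The map $\psi$ is $(L+1)$-Lipschitz, and $\|\psi(x)\|_2\ge\sqrt3/2$. Take $\varphi=\psi/\|\psi\|_2$. ∎

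### 5.2 All Scales and the Main Theorem

We combine soft partitions as follows. Let $(a_i)$ be nonnegative functions with $\sum_ia_i^2=1$, and let $\varphi^i$ be a soft partition of a set containing the support of $a_i$. The map $\Phi=\bigoplus_ia_i\varphi^i$ takes values in the unit sphere. Expanding the squares gives
$$\|\Phi(x)-\Phi(y)\|_2^2=\|a(x)-a(y)\|_2^2+\sum_ia_i(x)a_i(y)\,\|\varphi^i(x)-\varphi^i(y)\|_2^2,\tag{6}$$
where terms with $a_i(x)a_i(y)=0$ are omitted. Note that $\sum_ia_i(x)a_i(y)\le1$.

Fix a finite set $X\subseteq Z$, and let $B_X(x,\rho)$ denote a closed ball in $X$. The next lemma makes the cost at a point depend only on the growth of balls there.

**Lemma 5.3.** *Let $C\subseteq X$ and $\rho>0$. Put $C^+=\bigcup_{x\in C}B_X(x,\rho)$ and $g(x)=\log\big(|C^+|/|B_X(x,\rho)|\big)$. There is a soft partition $\varphi$ of $C$ at scale $48\rho$ such that, for all $x,y\in C$ with $\|x-y\|\le\rho$,*
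$$\|\varphi(x)-\varphi(y)\|_2\le O_p(S)\,g(x)^{1/p}\,\|x-y\|/\rho .$$

*Proof.* Define the increasing sets $C_0=\{x\in C:g(x)<\log2\}$ and $C_i=\{x\in C:g(x)<2^i\}$ for $i\ge1$. Let $C_i^*$ consist of the points of $C$ within distance $2\rho$ of $C_i$.

Any two $\rho$-balls centered in $C_0$ intersect, since each contains more than half of $C^+$. So $C_0^*$ has diameter at most $6\rho$, and we give it the constant soft partition $\varphi^0=1$.

For $i\ge1$, take a maximal subset of $C_i$ with pairwise distances greater than $2\rho$. Its $\rho$-balls are disjoint, so it has at most $e^{2^i}$ points. Every point of $C_i^*$ is within $4\rho$ of this subset. Lemma 5.2 gives a soft partition $\varphi^i$ of $C_i^*$ at scale $48\rho$, with Lipschitz constant $O_p(S2^{i/p}/\rho)$.

Let $\eta_i(x)=\min\{1,(2-\operatorname{dist}(x,C_i)/\rho)_+\}$, with $\eta_i=0$ if $i=-1$ or $C_i$ is empty. The functions $\lambda_i=\eta_i-\eta_{i-1}$ are nonnegative, sum to $1$, and vanish outside $C_i^*$. Put $a=\lambda/\|\lambda\|_2$ and $\varphi=\bigoplus_ia_i\varphi^i$.

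Suppose $\|x-y\|\le\rho$, and let $i$ be least with $x\in C_i$. Then $\lambda_j(x)=\lambda_j(y)=0$ for all $j>i$. If $i=0$, it follows that $\varphi(x)=\varphi(y)$. If $i\ge1$, then $2^i\le3g(x)$, and
$$\|a(x)-a(y)\|_2\le\frac{2\|\lambda(x)-\lambda(y)\|_2}{\|\lambda(x)\|_2}\le\frac{4(i+1)\|x-y\|}\rho .$$
Since $i+1=O(2^{i/p})$, the lemma follows from (6). ∎

**Theorem 5.4.** *Every $X\subseteq Z$ with $n\ge2$ points satisfies $c_2(X)=O_p(S(\log n)^{1/p})$.*

*Proof.* Let $\Delta_j=2^{-j}\operatorname{diam}(X)$ and $\rho_j=\Delta_j/48$. We construct soft partitions $\Phi^j$ of $X$ at scale $\Delta_j$, starting from $\Phi^0=1$. To obtain $\Phi^j$, apply Lemma 5.3 with $\rho=\rho_j$ to the support of each coordinate of $\Phi^{j-1}$, and combine the results as in (6).

If such a support $C$ contains $x$, then $C^+\subseteq B_X(x,128\rho_j)$. So the quantity $g(x)$ in Lemma 5.3 is at most
$$g_j(x)=\log\frac{|B_X(x,128\rho_j)|}{|B_X(x,\rho_j)|}.$$
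Since $128\rho_j=\rho_{j-7}$, telescoping gives $\sum_{j\ge1}g_j(x)\le7\log n$.

Define $F=\bigoplus_{j\ge0}\Delta_j\Phi^j$, and fix $x,y\in X$ at distance $d>0$.

*Lower bound.* Choose $j$ with $\Delta_j<d\le2\Delta_j$. The unit vectors $\Phi^j(x)$ and $\Phi^j(y)$ are orthogonal, so $\|F(x)-F(y)\|_2\ge d/\sqrt2$.

*Upper bound.* The levels with $\rho_j<d$ contribute at most $\sum_{j:\rho_j<d}2\Delta_j^2=O(d^2)$ to $\|F(x)-F(y)\|_2^2$. If $\rho_j\ge d$, iterating (6) gives
$$\Delta_j^2\,\|\Phi^j(x)-\Phi^j(y)\|_2^2\le O_p(S^2d^2)\sum_{i=1}^j4^{i-j}g_i(x)^{2/p}.$$
Summing over $j$ and using $2/p\ge1$, these levels contribute at most
$$O_p(S^2d^2)\sum_ig_i(x)^{2/p}\le O_p(S^2d^2)\,(7\log n)^{2/p}.\qquad∎$$

### 5.3 Clustering and Arbitrary Targets

For a soft partition $\varphi$, let $\varphi^2(x)$ be the probability vector $(\varphi_b(x)^2)_b$. By Cauchy–Schwarz,
$$\|\varphi^2(x)-\varphi^2(y)\|_1\le2\|\varphi(x)-\varphi(y)\|_2.\tag{7}$$

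**Theorem 5.5.** *Every $X\subseteq Z$ with $n\ge2$ points satisfies $\mathrm{SEP}(X)=O_p(S(\log n)^{1/p})$.*

*Proof.* Apply Lemma 5.2 with $C=A=X$ and $\rho=\Delta/12$, and round as in [KT02]. Draw independent uniform pairs $(b_i,t_i)\in X\times[0,1]$, and assign $x$ to $b_i$ for the first $i$ with $t_i<\varphi_{b_i}(x)^2$. Each cluster has diameter at most $\Delta$.

Points $x,y$ are separated only if the first pair accepted by either one is rejected by the other. This has probability
$$\frac{\|\varphi^2(x)-\varphi^2(y)\|_1}{\sum_b\max\{\varphi_b(x)^2,\varphi_b(y)^2\}}.$$
The denominator is at least $1$, so (7) completes the proof. ∎

The next proof is the Whitney-type construction of [JLS86, LN05], applied to our soft partitions.

**Theorem 5.6.** *If $X\subseteq Z$ has $n\ge2$ points, every $1$-Lipschitz map $f$ from $X$ to a normed space extends to $Z$ with Lipschitz constant $O_p(S(\log n)^{1/p})$.*

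*Proof.* As in Theorem 4.2, it suffices to extend to a finite $V\supseteq X$ with values in $\operatorname{conv}f(X)$. Write $\delta_x=\operatorname{dist}(x,X)$. For $j\in\mathbb Z$, let $\varphi^j$ be given by Lemma 5.2 with $A=X$, $\rho=2^{j+2}$ and $C=\{x\in V:\delta_x\le2^{j+2}\}$. Set $F=f$ on $X$. Off $X$, set
$$F(x)=\sum_j\lambda_j(x)F_j(x),\qquad F_j(x)=\sum_b\varphi^j_b(x)^2f(b),\qquad\lambda_j(x)=\big(1-|j-\log_2\delta_x|\big)_+ .$$
The weights $\lambda_j(x)$ sum to $1$ and vanish unless $2\delta_x<2^{j+2}<8\delta_x$. Hence for all $x\in V$ and $a\in X$,
$$\|F(x)-f(a)\|\le48\delta_x+\|x-a\|.\tag{8}$$

Take $x,y$ at distance $d$ with $\delta_y\le\delta_x$, and let $a\in X$ be nearest to $x$. If $d\ge\delta_x/2$, then (8) places both $F(x)$ and $F(y)$ within $O(d)$ of $f(a)$.

Otherwise $\delta_y>\delta_x/2$. Every $j$ with $\lambda_j(x)+\lambda_j(y)>0$ then satisfies $\delta_x<2^{j+2}<8\delta_x$. There are at most three such $j$, and for each of them $F_j$ is defined at both points. Write
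$$F(x)-F(y)=\sum_j\lambda_j(x)\big(F_j(x)-F_j(y)\big)+\sum_j\big(\lambda_j(x)-\lambda_j(y)\big)\big(F_j(y)-f(a)\big).$$
All values $f(b)$ that occur here are within $O(\delta_x)$ of $f(a)$. By (7), the first sum has norm $O_p(S(\log n)^{1/p}d)$. Since $|\lambda_j(x)-\lambda_j(y)|=O(d/\delta_x)$, the second has norm $O(d)$. ∎

## 6 Lower Bounds

**Proposition 6.1.** *For every $1<p<2$, the dependence on $N$ in Theorem 3.4 and on $n$ in Theorem 5.5 is optimal, already for the $(p,1)$-smooth space $\ell_p$.*

*Proof.* In $\ell_p^d$, let $D_t=\varepsilon_te_t$ for the standard basis vectors $e_t$, and let $W=d^{-1/q}\{-1,1\}^d$. Then $|\sum_tD_t|_W=d^{1/p}$, while $\sum_t\|D_t\|^2=d$. Hence $K(2^d)\ge d^{1/p-1/2}$.

Next take $X=\{0,1\}^d\subseteq\ell_p^d$ and $\Delta=(d/4)^{1/p}$. A cluster $C$ of diameter at most $\Delta$ lies in a Hamming ball of radius $d/4$, so $|C|\le2^{0.82d}$. By the edge-isoperimetric inequality, $C$ spans at most $\frac12|C|\log_2|C|$ edges of the cube. Every partition into such clusters therefore cuts at least a $0.18$ fraction of the edges. Edges have length $1$, so $\mathrm{SEP}(X)\ge0.18\Delta=\Omega((\log|X|)^{1/p})$. ∎

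## 7 Conclusion

We showed that uniform convexity alone gives a polynomial improvement over the general bounds for Euclidean embedding, Lipschitz extension and clustering. Smoothness of the norm enters only through Theorem 3.4, where random submatrices remove the dependence on the length of a martingale.

Two questions remain. The first is the correct exponent in Theorem 5.4. Proposition 6.1 shows that the soft partitions of Lemma 5.2 cannot be improved. Yet subsets of $L_p$ have distortion $O(\sqrt{\log n})$ [CNR24], and this might hold in every superreflexive space.

The second is whether nontrivial Rademacher type, or even finite cotype, suffices for distortion $o(\log n)$. According to [OAI26], nontrivial Markov type forces superreflexivity, which suggests that this question needs a different method.
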